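# The free boundary Euler equations with Hölder continuous vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence and uniqueness for the three-dimensional free boundary Euler equations, without surface tension, for initial velocities of class $C^{1,\alpha}$, where $\alpha>0$ is arbitrary. The vorticity is only Hölder continuous, up to the free surface. Further regularity is required only of the initial surface and of its normal velocity. The proof combines a wave equation for the Newtonian potential of the fluid with a Strichartz estimate.

## 1. Introduction

Since the work of Lichtenstein and Gunther [14, 17], it has been known that the Euler equations in a fixed domain can be solved locally in time for velocities in $C^{1,\alpha}$, for any $\alpha>0$. For a fluid with a free surface, the existence theorems with general vorticity are set in Sobolev spaces. In three dimensions, the best of them require the vorticity to have more than $3/2$ derivatives in $L^2$. The purpose of this paper is to construct free boundary flows whose vorticity is merely Hölder continuous.

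The obstacle is that the free surface carries dispersive waves, whose evolution is unbounded on Hölder spaces. Rough vorticity excites these waves even when the initial surface is smooth.

The proof has two parts. We first derive a wave equation for the Newtonian potential of the fluid domain, and we estimate its solutions in $L^2$ on small balls. The vorticity enters this estimate only through pointwise norms of the velocity and of its material derivatives. We then control these pointwise norms by a Strichartz estimate. For the second part we follow the strategy introduced for irrotational gravity waves by Alazard, Burq and Zuily [4].

### 1.1. The equations

The fluid occupies a bounded connected open set $\Omega_t\subset\mathbf R^3$, with boundary $\Gamma_t$ and outer unit normal $n$. With $D_t=\partial_t+v\cdot\nabla$, the equations are

$$
D_tv+\nabla p=0,\quad \operatorname{div}v=0\ \text{ in }\Omega_t,\qquad p=0\ \text{ on }\Gamma_t,\qquad \Gamma_t\text{ moves with the fluid}. \tag{1.1}
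$$

A constant gravity field can be removed by passing to a freely falling frame. The pressure solves $-\Delta p=\operatorname{tr}(\nabla v)^2$. We denote by $\omega=\operatorname{curl}v$ the vorticity and by $a=-\partial_np$ the Taylor coefficient. The acceleration and its material derivative are

$$
A=D_tv=-\nabla p,\qquad J=D_tA .
$$

Thus $A=an$ on $\Gamma_t$. For $\gamma\notin\mathbf N$, $C^\gamma$ is the Hölder space of order $\gamma$, up to the boundary.

### 1.2. Known regularity thresholds

In a fixed domain, $C^{1,\alpha}$ is the classical setting for the Cauchy problem. It is also the setting of Elgindi's blow-up theorem [11]. The endpoint $C^1$ is ill-posed [8, 12].

With a free surface and vorticity, a priori estimates under the Taylor sign condition $a\ge c_0>0$ are due to Christodoulou and Lindblad [9]. Existence was proved by Lindblad [18] and by Coutand and Shkoller [10]; see also [16, 21]. The threshold $v\in H^s$, $s>5/2$, was reached by Wang, Zhang, Zhao and Zheng [23] for graphs, and by Ifrim, Pineau, Tataru and Taylor [15] for bounded domains. The uniqueness theorem and the continuation criterion of [15] involve only pointwise norms, but existence there still requires $\omega_0\in H^{3/2+}$.

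For irrotational waves, one can go below the Lipschitz threshold by using dispersion [2, 4] or normal forms [3]. Hölder data were treated in [5], again without vorticity, through uniformly local Sobolev spaces. We know of no existence result which allows general $C^\alpha$ vorticity up to the free surface.

The following count explains why all $\alpha>0$ can be reached in three dimensions. Vorticity of class $C^\alpha$ generates surface waves of class $C^{2+\alpha}$. A wave of frequency $\lambda$ travels a distance $\lambda^{-1/2}$ in unit time, so focusing can amplify it by a factor $\lambda^{1/2}$. The surface should therefore remain in $C^{3/2+}$, which is just what the criterion of [15] requires.

### 1.3. Reformulation of the equations

Let $G(x)=1/(4\pi|x|)$, let $h$ be a derivative of $G$, and let $x(t)$ be a path outside the fluid. Since $h(x(t)-\cdot)$ is harmonic in $\Omega_t$ and $p=0$ on $\Gamma_t$, the pressure disappears from the identity

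$$
\frac{d^2}{dt^2}\int_{\Omega_t}h(x-x')\,dx'=\ddot x\cdot\int_{\Omega_t}\nabla h(x-x')\,dx'+\int_{\Omega_t}\nabla^2h(x-x')\big(\dot x-v(x'),\dot x-v(x')\big)\,dx'. \tag{1.2}
$$

If the path follows a boundary particle closely, then $\ddot x\approx an$. Moreover, $n\cdot\nabla$ acts like $-|D|$ on exterior harmonic functions. So (1.2) is a gravity wave equation whose source is quadratic in velocity increments.

We shall differentiate it twice more in time. This costs half a derivative at each step for the waves, and nothing for the vortical part of the flow. Testing against harmonic functions is a classical device for water waves, see for instance [1]. Energies built from material derivatives appear in [9, 15].

### 1.4. Local existence

We use the following results. A *collar* is a small $C^{1+\epsilon}$ neighborhood of a smooth surface. Domains are *uniformly* $C^{1+\epsilon}$ if, in balls of a fixed radius centered on the boundary, they are subgraphs with bounded $C^{1+\epsilon}$ norm.

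**Theorem 1.1** (from [15]). *Let $\epsilon>0$.*

*(i) Smooth data with $\min a_0>0$ generate a smooth solution. It can be continued as long as $a$ is bounded below by a positive constant, the domains are uniformly $C^{1+\epsilon}$, and*

$$
\sup_t\|v\|_{C^{1/2+\epsilon}}+\int\big(\|v\|_{W^{1,\infty}}+\|\Gamma_t\|_{C^{3/2}}\big)dt<\infty .
$$

*(ii) Given $\Gamma_0\in C^{3/2}$ and $v_0\in W^{1,\infty}$, there is at most one solution which stays in a given collar, satisfies the bounds in (i), and has $\int\|D_tp\|_{W^{1,\infty}}dt<\infty$.*

Our main result is the following.

**Theorem 1.2.** *Let $0<\alpha<1/2$. Let $\Omega_0\subset\mathbf R^3$ be a bounded domain with boundary of class $C^{5/2+\alpha}$. Let $v_0$ be a divergence free vector field such that*

$$
v_0\in C^{1+\alpha}(\overline\Omega_0),\qquad v_0\cdot n\in C^{3/2+\alpha}(\Gamma_0),\qquad \min a_0>0 .
$$

*There exist $q\in[4,\infty)$ and $\delta\in(0,\alpha)$, depending only on $\alpha$, a time $T>0$, and a solution of (1.1) on $[0,T]$ with these data, such that $\inf a>0$ and*

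$$
\sup_{t\le T}\Big(\|v\|_{C^{7/8}}+\|\Gamma_t\|_{C^{11/8}}+\|\omega\|_{C^\delta}+\|D_tp\|_{C^{1+\delta}}\Big)+\int_0^T\Big(\|v\|_{C^{1+\delta}}+\|\Gamma_t\|_{C^{3/2+\delta}}\Big)^qdt<\infty .
$$

*This solution is unique in the class of Theorem 1.1 (ii).*

**Remark 1.3.** (i) The hypotheses do not restrict the vorticity. Take any divergence free $C^{1+\alpha}$ field in a smooth domain, and subtract a harmonic gradient to make it tangent to the boundary. Then add $\lambda(x_1,-x_2,0)$. For large $\lambda$, the Hopf lemma gives $\min a_0>0$, and the vorticity has not changed.

(ii) If $v_0\in C^{3/2+\alpha}$, the condition on $v_0\cdot n$ is automatic.

(iii) We do not claim that the initial Hölder exponents persist, nor that the exponents assumed on $\Gamma_0$ are optimal.

### 1.5. A priori estimates

Fix a smooth bounded domain $\Omega_*$, the exponent $\alpha$, and constants $c_0,M>0$.

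**Assumption 1.4.** We consider smooth solutions of (1.1) such that:

1. $\Omega_0=\chi(\Omega_*)$, where $\chi$ is a diffeomorphism with $\|\chi\|_{C^{5/2+\alpha}}+\operatorname{Lip}\chi^{-1}\le M$;
2. $\|v_0\|_{C^{1+\alpha}}+\|v_0\cdot n\|_{C^{3/2+\alpha}}\le M$;
3. $a_0\ge c_0$.

Given a large number $q$, set

$$
s=\frac12+\frac7{8q},\qquad \delta=\frac1{16q},\qquad \mathcal B(t)=1+\|v\|_{C^{1+\delta}}+\|A\|_{C^{1/2+\delta}}+\|J\|_{C^\delta}. \tag{1.3}
$$

**Theorem 1.5.** *There is $q=q(\alpha)$ with the following property. For every small $\varepsilon>0$ there is $T_1>0$, depending only on $\varepsilon,\Omega_*,\alpha,c_0,M$, such that every solution on $[0,T]$, $T\le T_1$, which satisfies Assumption 1.4 obeys*

$$
\int_0^T\mathcal B^q\,dt\le\varepsilon. \tag{1.4}
$$

### 1.6. The Strichartz estimate

Let $d(x)=\operatorname{dist}(x,\Gamma_t)$. In Section 6 we define the unknowns $\Phi_2$ and $\Phi_3$. They are the second and third derivatives of $\nabla^6(G*1_{\Omega_t})$ along an exterior extension of the flow. The main step towards Theorem 1.5 is the following estimate.

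**Theorem 1.6.** *Suppose that Assumption 1.4 holds, and that (1.4) holds with $\varepsilon$ small. Then, for all small $r$,*

$$
\Big\|\sup_{x\notin\Omega_t,\ r\le d(x)\le2r}\big(d^5|\Phi_3|+d^{9/2}|\Phi_2|\big)\Big\|_{L^q(0,T)}\le Cr^{1/(8q)},
$$

*where $C$ depends only on $\Omega_*,\alpha,c_0,M$.*

As in [4], we regularize the coefficients at a scale tied to the frequency, follow the flow, prove a dispersive estimate on short time intervals, and glue the pieces. This method goes back to Bahouri and Chemin [7] and to Tataru [22], whose way of choosing the intervals we also use. Our intervals are short enough for the coefficients to be frozen, so the parametrix is explicit. The localization of the energy at the scale $\lambda^{-1/2}$ reflects the pseudo-local property of gravity waves studied by Nguyen [20].

The dispersive gain is what closes the argument. Our energy estimate requires $s<\frac12+\frac1q$. To control $\mathcal B$ by Bernstein's inequality we would need $s>\frac12+\frac1q$, whereas the Strichartz estimate needs only $s>\frac12+\frac3{4q}$.

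**Conventions.** In Sections 2–8 we suppose that Assumption 1.4 and (1.4) hold, with $\varepsilon$ small. Implicit constants depend on $\Omega_*,\alpha,c_0,M,q$, but not on $\varepsilon$, on $T$ or on the solution.

The letter $N$ denotes an absolute integer, independent of $q$, which increases finitely many times. We take $q\ge\max(4,1/\alpha)$ and $q\ge N$ for the last value of $N$. In particular $\int\mathcal B^Ndt\le\varepsilon$. After a dilation, all relevant distances are less than $1$.

## 2. Estimates at fixed time

Let $X(t,\cdot):\Omega_0\to\Omega_t$ be the flow of $v$.

**Lemma 2.1.** *We have $\|\nabla X-I\|_{C^\delta}\lesssim\varepsilon$ and $a\ge c_0/2$. Moreover,*

$$
\|v\|_{C^{7/8}}+\|A\|_{C^{3/8}}+\|\omega\|_{C^\delta}\lesssim1 .
$$

*The domains $\Omega_t$ are uniformly $C^{11/8}$, and $\|\Gamma_t\|_{C^{3/2+\delta}}\lesssim\mathcal B$.*

*Proof.* The bound on $\nabla X$ follows from Gronwall's lemma. The bound on $\omega$ then follows from Cauchy's formula $\omega\circ X=(\nabla X)\omega_0$. By the Schauder estimates, $\|A_0\|_{C^{1+\alpha}}\lesssim1$. Also $|A\circ X-A_0|\le\int\mathcal B\le\varepsilon$, which gives the lower bound on $a$. Hence $A$ and $v$ are bounded.

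Let $\rho=|y-y'|$, $\tau=\rho^{1/2}$, and $g(t)=v(t,X(t,y))-v(t,X(t,y'))$. Then $|g|\lesssim\mathcal B\rho$ and $|g'|\lesssim\mathcal B\rho^{1/2}$. For $t\ge\tau$,

$$
|g(t)|\le\frac1\tau\int_{t-\tau}^t|g|+\int_{t-\tau}^t|g'|\lesssim\rho^{1-1/(2q)} .
$$

For $t\le\tau$ the same bound follows by integrating from $0$. The increments of $A$ satisfy $|g|\lesssim\mathcal B\rho^{1/2}$ and $|g'|\lesssim\mathcal B$, and the same argument gives $|g|\lesssim\rho^{1/2-1/(2q)}$.

The statements on $\Gamma_t$ follow because $X$ is bi-Lipschitz and $n=A/a$. ∎

For $x\notin\Gamma_t$, let $f^\sharp(x)$ be the $L^{12}$ mean of $f$ on the Whitney ball $B(x,d(x)/2)$. Let $f^*(x)$ be the supremum of $|f|$ on this ball.

We write $((\nabla v)^TA)_i=\partial_iv_jA_j$. Commuting derivatives with $D_t$ gives

$$
\begin{gathered}
J=-\nabla D_tp-(\nabla v)^TA,\qquad \operatorname{div}A=\operatorname{tr}(\nabla v)^2,\qquad\operatorname{curl}A=0,\\
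\operatorname{div}J=3\operatorname{tr}(\nabla v\nabla A)-2\o{\rm tr}(\nabla v)^3,\qquad|\operatorname{curl}J|\lesssim|\nabla v||\nabla A| .
\end{gathered} \tag{2.1}
$$

The interior Calderón–Zygmund estimates for the divergence and the curl yield

$$
(\nabla v)^\sharp\lesssim d^{-1/8},\qquad(\nabla A)^\sharp\lesssim\min\big(d^{-5/8},\mathcal B^2d^{-1/2+\delta}\big). \tag{2.2}
$$

These bounds hold with any finite exponent in place of $12$.

**Lemma 2.2.** *We have*

$$
\|D_tp\|_{C^{1+\delta}}\lesssim1,\qquad |D_tJ|\lesssim|\nabla A|+\mathcal B^N,\qquad \|v\|_{C^{1+\delta}}\lesssim1+\|J\|_{C^\delta}.
$$

*Proof.* Suppose that $-\Delta Q=\operatorname{div}g_1+g_2$ in $\Omega_t$ and $Q=0$ on $\Gamma_t$. Then

$$
\|Q\|_{C^{1+\delta}}\lesssim\|g_1\|_{C^\delta}+L,\qquad L=\sup d^{1-2\delta}g_2^\sharp. \tag{2.3}
$$

Indeed, $\int_{B_r\cap\Omega_t}|g_2|\lesssim Lr^{2+2\delta}$ for every ball $B_r$. So $\nabla G*(1_{\Omega_t}g_2)$ has $C^\delta$ norm $\lesssim L$, and $g_2$ is the divergence of a $C^\delta$ field. The estimate now follows from [13, §8.11].

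Since $(\nabla v)^TA=A\cdot\nabla v+A\times\omega$, (2.1) gives

$$
-\Delta D_tp=\operatorname{div}(A\times\omega)+4\operatorname{tr}(\nabla v\nabla A)-2\operatorname{tr}(\nabla v)^3 .
$$

The function $D_tp$ vanishes on $\Gamma_t$, so the first claim follows from (2.2) and (2.3).

Next, apply $D_t$ to the first identity in (2.1). We obtain

$$
D_tJ=-\nabla D_t^2p-\tfrac12\nabla|A|^2+g,\qquad\|g\|_{C^\delta}\lesssim\mathcal B^N .
$$

We take the divergence and use

$$
\begin{aligned}
\tfrac12\Delta|A|^2&=\operatorname{div}(A\operatorname{div}A)+|\nabla A|^2-(\operatorname{div}A)^2,\\
\operatorname{div}D_tJ&=4\operatorname{div}(J\cdot\nabla v)+O(|\nabla A|^2+|\nabla v|^4).
\end{aligned}
$$

By (2.2) and (2.3), $\|D_t^2p\|_{C^{1+\delta}}\lesssim\mathcal B^N$. This proves the second claim.

Finally, $\Delta v=-\operatorname{curl}\omega$ in $\Omega_t$, and $\partial_nv=\omega\times n-a^{-1}(J+\nabla D_tp)$ on $\Gamma_t$. Subtract from $v$ the Biot–Savart field of a $C^\delta$ extension of $\omega$. What remains is harmonic and has $C^\delta$ Neumann data. The third claim follows from the classical estimate for the Neumann problem [19]. ∎

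## 3. Smoothing and extending the flow

Take a Whitney partition of unity $(\chi_i)$ in an exterior neighborhood of $\Gamma_0$. To each $\chi_i$ attach a ball $B_i\subset\Omega_0$ whose radius, depth and distance to $\operatorname{supp}\chi_i$ are comparable to the size of $\operatorname{supp}\chi_i$. Set

$$
\mathcal Ef=\sum_i\chi_i\,\Pi_if,
$$

where $\Pi_i$ is the $L^2(B_i)$ projection onto affine functions. The extension operator $\mathcal E$ is linear and independent of time. It reproduces affine functions and is bounded on Lipschitz functions.

Let $X^e=\mathcal EX$. By Lemma 2.1, $X$ and $X^e$ are restrictions of one bi-Lipschitz map of $\mathbf R^3$ close to the identity. Hence $X^e(t,\cdot)$ parametrizes a neighborhood of

$$
\mathcal O_t=\{x\notin\overline\Omega_t:\ d(x)<r_1\}
$$

for some fixed $r_1>0$, and it preserves the distance to the boundary up to a factor.

For a function $w$ on $\Omega_t$, define $w^e$ by $w^e\circ X^e=\mathcal E(w\circ X)$. For $i\ge0$ and any constant $c$,

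$$
d^i|\nabla^i(w^e-c)(x)|\lesssim d^{-3}\int_{Q(x)}|w-c|,\qquad Q(x)=\{x'\in\Omega_t:\ |x-x'|\le Cd(x),\ d(x')\ge d(x)/C\}. \tag{3.1}
$$

We set

$$
(v_1,v_2,v_3,v_4)=(v,A,J,D_tJ),\qquad u_j=v_j^e,\qquad\mathcal D=\partial_t+u_1\cdot\nabla,\qquad\pi=-p^e .
$$

Because $\mathcal E$ is independent of time, $\mathcal Du_j=u_{j+1}$ and $\mathcal D\pi=-(D_tp)^e$.

For $x\in\mathcal O_t$ and $x'\in\Omega_t$, write

$$
\xi_0=x-x',\qquad \xi_j=u_j(x)-v_j(x'),\qquad D=|x-x'|.
$$

By (2.1) and Lemma 2.2, $|J|\lesssim1+|\nabla v|$. Together with (3.1) and Section 2, this gives

$$
\begin{gathered}
|\xi_1|\lesssim\min(\mathcal BD,D^{7/8}),\qquad|\xi_2|\lesssim\min(\mathcal BD^{1/2},D^{3/8}),\qquad|u_3|\lesssim\min(\mathcal B,d^{-1/8}),\\
d^i|\nabla^iu_j|\lesssim\min\big(\mathcal Bd^{(3-j)/2},d^{11/8-j/2}\big)\qquad(i\ge1,\ 1\le j\le3).
\end{gathered} \tag{3.2}
$$

Let $z\in\Gamma_t$ be a point nearest to $x$. For $\gamma=3/8$ or $1/2$,

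$$
-p(x')=A(z)\cdot(x'-z)+O\big(\|A\|_{C^\gamma}|x'-z|^{1+\gamma}\big).
$$

The map $w\mapsto w^e$ reproduces affine functions of $x'$, since $X^e=\mathcal EX$. Therefore, for $d\le r_0$ with $r_0\ll r_1$ small enough,

$$
\pi\approx d,\qquad|\nabla\pi-u_2|\lesssim\mathcal Bd^{1/2},\qquad|\mathcal D\pi|\lesssim d. \tag{3.3}
$$

The last bound uses Lemma 2.2 and the vanishing of $D_tp$ on $\Gamma_t$.

## 4. Function spaces

In this section and the next one, $t$ is fixed and omitted. Functions are defined on $\Omega$ or on $\mathcal O$, and extended by zero.

For dyadic $r$, let $\Sigma_r=\{r\le d<2r\}$. For $\rho\ge r$, set

$$
N_\rho(f;r)=\Big\|\Big(\frac1{r\rho^2}\int_{\Sigma_r\cap B(z,4\rho)}|f|^2\Big)^{1/2}\Big\|_{L^q(\Gamma,\,dS(z))}.
$$

Cover balls of radius $\rho$ by balls of radius $\rho'$, and use Jensen's inequality and $\ell^2\subset\ell^q$. This gives

$$
N_\rho(f;r)\lesssim N_{\rho'}(f;r)\lesssim(\rho/\rho')^{1-2/q}N_\rho(f;r),\qquad r\le\rho'\le\rho. \tag{4.1}
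$$

We use the three norms

$$
\|f\|_{1,\sigma}=\sup_rr^{-\sigma}N_{\sqrt r}(f;r),\qquad\|f\|_{2,\sigma}=\big\||f|^2\big\|_{1,2\sigma}^{1/2},\qquad\|f\|_{\infty,\sigma}=\sup d^{-\sigma}|f| ,
$$

and the exponents

$$
\kappa_1=\tfrac12-\tfrac1q,\qquad\kappa_2=\tfrac12\kappa_1,\qquad\kappa_\infty=0 .
$$

Clearly

$$
\|f\|_{1,\sigma}\lesssim\|f\|_{2,\sigma}\lesssim\|f\|_{\infty,\sigma},\qquad\|f\|_{2,(\sigma+\sigma')/2}^2\le\|f\|_{1,\sigma}\|f\|_{\infty,\sigma'}. \tag{4.2}
$$

Changing the aperture of the Whitney balls changes the norms of $f^\sharp$ and $f^*$ only by a constant factor.

For real $\lambda,\mu$, define

$$
\mathcal K_{\lambda,\mu}f(x)=\int\frac{d(x)^\lambda\,d(x')^{\mu-1}}{(d(x)+d(x')+|x-x'|)^{\lambda+\mu+2}}\,|f(x')|\,dx'.
$$

The function $\mathcal K_{\lambda,\mu}f$ is essentially constant on Whitney balls, and it dominates the means of $|f|$ on them. By Fubini's theorem, $\mathcal K_{\lambda,\mu}f\lesssim\mathcal K_{\lambda,\mu}f^\sharp$.

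**Lemma 4.1.** *Let $\nu\in\{1,2,\infty\}$, $\lambda>\sigma+\kappa_\nu$ and $\mu>-\sigma$. Then $\|\mathcal K_{\lambda,\mu}f\|_{\nu,\sigma}\lesssim\|f\|_{\nu,\sigma}$.*

*Proof.* For $x\in\Sigma_r$, a dyadic decomposition gives

$$
\mathcal K_{\lambda,\mu}f\lesssim\sum_{R\ge r}\sum_{r'\le R}\Big(\frac rR\Big)^\lambda\Big(\frac{r'}R\Big)^\mu g_{R,r'},\qquad g_{R,r'}(x)=\frac1{r'R^2}\int_{\Sigma_{r'}\cap B(x,CR)}|f| .
$$

Since $R\le\sqrt R$, Jensen's inequality and (4.1) give

$$
N_{\sqrt r}(g_{R,r'};r)\lesssim(R/r)^{\kappa_1}N_{\sqrt R}(g_{R,r'};r)\lesssim(R/r)^{\kappa_1}N_{\sqrt R}(f;r')\lesssim(R/r)^{\kappa_1}N_{\sqrt{r'}}(f;r').
$$

For $\nu=2$, apply this to $|f|^2$ and take the square root. For $\nu=\infty$, bound $g_{R,r'}$ by the supremum of $|f|$ on $\Sigma_{r'}$. It remains to observe that

$$
\sum_{R\ge r}\sum_{r'\le R}(r/R)^{\lambda-\kappa_\nu}(r'/R)^\mu r'^\sigma\lesssim r^\sigma .
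$$

∎

We shall also need weighted Poincaré inequalities. Apply the Poincaré and trace inequalities on the balls $B(x,2^jd(x))$, $j\ge0$, sum over $j$, and use (3.1). For $x\in\mathcal O$ and $\lambda>0$ this gives

$$
\begin{aligned}
\int_\Omega\frac{d^\lambda}{D^{\lambda+3}}|w^e(x)-w(x')|\,dx'+\int_\Gamma\frac{d^\lambda}{D^{\lambda+2}}|w^e(x)-w(x')|\,dS(x')&\lesssim\mathcal K_{\lambda,0}(d\nabla w)(x),\\
\int_\Omega\frac{d^\lambda}{D^{\lambda+3}}|w^e(x)-w(x')|^2\,dx'&\lesssim\mathcal K_{\lambda,-1}(|d\nabla w|^2)(x),
\end{aligned} \tag{4.3}
$$

where $d=d(x)$ on the left.

In the next lemma, $|f|_{\rm far}$ is the supremum of $|f|+|\nabla f|$ over the points of the domain of $f$ where $d\ge r_0$.

**Lemma 4.2.** *Let $\sigma<-\kappa_\nu$, and let $r_0$ be small enough. For smooth bounded $f$ on $\Omega$ or on $\mathcal O$,*

$$
\|f\|_{\nu,\sigma}\lesssim\|d\nabla f\|_{\nu,\sigma}+|f|_{\rm far}. \tag{4.4}
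$$

*On $\mathcal O$ we also have*

$$
\|f\|_{\nu,\sigma}\lesssim\|d\,u_2\cdot\nabla f\|_{\nu,\sigma}+\|(d^2\Delta f)^*\|_{\nu,\sigma}+|f|_{\rm far}. \tag{4.5}
$$

*Proof.* Let $z$ be a boundary point nearest to $x$. Let $x_\tau$, $0\le\tau\le r_*$, be the segment which starts at $x$ and moves away from $z$ at unit speed. If $r_*$ is a small geometric constant, then $d(x_\tau)\approx d(x)+\tau$. Choose $\mu>-\sigma$. By Lemma 4.1, $\mathcal K_{0,\mu}$ is bounded.

Along a chain of Whitney balls centered on the segment, the mean of $f$ on the ball at $x$ is bounded by $\mathcal K_{0,\mu}(d\nabla f)+|f|_{\rm far}$. The deviation of $f$ from this mean is controlled by Poincaré's inequality. This proves (4.4).

For (4.5), note that the segment is parallel to the constant vector $A(z)$. The interior estimate for the Laplacian bounds $|A(z)\cdot\nabla f(x_\tau)|$ by the mean of $|A(z)\cdot\nabla f|$ on the Whitney ball at $x_\tau$, plus $Cd\,(\Delta f)^*$. On this ball, $|u_2-A(z)|\lesssim d^{3/8}$. Integrating in $\tau$, we find

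$$
|f|\lesssim\mathcal K_{0,\mu}\big(d|u_2\cdot\nabla f|+(d^2\Delta f)^*+d^{11/8}|\nabla f|\big)+|f|_{\rm far}.
$$

By the interior estimate again,

$$
\|d^{11/8}\nabla f\|_{\nu,\sigma}\le Cr_0^{3/8}\big(\|f\|_{\nu,\sigma}+\|(d^2\Delta f)^*\|_{\nu,\sigma}\big)+C(r_0)|f|_{\rm far},
$$

with $C$ independent of $r_0$. The term in $\|f\|_{\nu,\sigma}$ is absorbed when $r_0$ is small. ∎

From now on $r_0$ is fixed.

## 5. An elliptic estimate

Let $h=\nabla^6G$. Contractions below act only on the derivatives that are added to $h$. We show that a vector field is controlled by its divergence, its curl, and its moments against $\nabla h$.

**Proposition 5.1.** *Let $w$ be a smooth vector field on $\overline\Omega$. Set $g=|\operatorname{div}w|+|\operatorname{curl}w|$ and*

$$
m_w(x)=d(x)^5\Big|\int_\Omega\nabla h(x-x')\cdot\big(w^e(x)-w(x')\big)\,dx'\Big|,\qquad x\in\mathcal O .
$$

*If $0<\sigma<1-\kappa_\nu$, then*

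$$
\|(d\nabla w)^\sharp\|_{\nu,\sigma}\lesssim\|m_w\|_{\nu,\sigma}+\|(dg)^\sharp\|_{\nu,\sigma}+\|w\|_{L^1(\Omega)} .
$$

*Proof.* Let $\mathsf S$ be the single layer potential on $\Gamma$. For any constant vector $c$, the Helmholtz formula applied to $1_\Omega(w-c)$ reads

$$
1_\Omega(w-c)=w^0+B_1+B_2\quad\text{off }\Gamma, \tag{5.1}
$$

where

$$
\begin{gathered}
w^0=-\nabla G*(1_\Omega\operatorname{div}w)+\operatorname{curl}G*(1_\Omega\operatorname{curl}w),\\
B_1=\nabla\mathsf S[(w-c)\cdot n],\qquad B_2=-\operatorname{curl}\mathsf S[n\times(w-c)] .
\end{gathered}
$$

Split the integral defining $w^0$ into a part near $x$ and the rest. The Calderón–Zygmund inequality bounds the first part of $(d\nabla w^0)^\sharp$ by $(dg)^\sharp$, with a larger aperture. The rest is bounded by $\mathcal K_{1,0}(dg)$. By Lemma 4.1,

$$
\|(d\nabla w^0)^\sharp\|_{\nu,\sigma}\lesssim\|(dg)^\sharp\|_{\nu,\sigma}. \tag{5.2}
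$$

It remains to estimate $\tilde w=w-w^0$, which is harmonic in $\Omega$.

Let $x\in\Omega$ with $d=d(x)$ small, and let $z\in\Gamma$ be nearest to $x$. Let $\varrho$ be the reflection in the tangent plane at $z$, and let $\mathsf R$ be its linear part. For $y\in B(x,d/4)$, the point $\varrho y$ is exterior and $d(\varrho y)\approx d$.

We have $\mathsf R\nabla G(\varrho y-x')=\nabla G(y-\varrho x')$, and $\mathsf R$ reverses vector products. Therefore

$$
\mathsf RB_1(\varrho y)=\int_\Gamma\nabla G(y-\varrho x')\,(w-c)\cdot n\,dS,\qquad
\mathsf RB_2(\varrho y)=\int_\Gamma\nabla G(y-\varrho x')\times\mathsf R\big(n\times(w-c)\big)dS .
$$

For $x'\in\Gamma$ and $\tau$ tangent to $\Gamma$ at $x'$,

$$
|\varrho x'-x'|\lesssim|x'-z|^{11/8},\qquad|\mathsf R\tau-\tau|\lesssim|x'-z|^{3/8}|\tau| .
$$

It follows that the fifth derivatives in $y$ of $B_1(y)-\mathsf RB_1(\varrho y)$ and of $B_2(y)+\mathsf RB_2(\varrho y)$ are bounded by

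$$
C\int_\Gamma|\varrho y-x'|^{-7+3/8}|w-c|\,dS .
$$

By (5.1), $B_2=-B_1-w^0$ at $\varrho y$. So, up to this error, $\nabla^5\tilde w(y)$ is the fifth derivative of $2\mathsf RB_1(\varrho y)+\mathsf Rw^0(\varrho y)$. The divergence theorem gives

$$
\nabla^5B_1(\varrho y)=\int_\Omega\big(h(\varrho y-x')\operatorname{div}w-\nabla h(\varrho y-x')\cdot(w-c)\big)dx' .
$$

Now choose $c=w^e(\varrho y)$, use (4.3), and average over $y$. Since $\nabla^5\tilde w$ is harmonic, we obtain

$$
d^5|\nabla^5\tilde w(x)|\lesssim\mathcal K_{5,0}m_w+\mathcal K_{5,0}(dg)+d^{3/8}\mathcal K_{37/8,0}(d\nabla w).
$$

We use this where $d\le\rho$, for a small $\rho$. Where $d\ge\min(\rho,r_0)$, the derivatives of $\tilde w$ are bounded by $C(\rho)(\|w\|_{L^1}+\|g\|_{L^1})$, and $\|g\|_{L^1}\lesssim\|(dg)^\sharp\|_{\nu,\sigma}$ because $\sigma>0$.

Apply (4.4) to $\nabla^j\tilde w$ with exponent $\sigma-j$, for $j=1,\dots,4$. This is allowed because $\sigma-1<-\kappa_\nu$. With (5.2) and Lemma 4.1, we get

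$$
\|(d\nabla w)^\sharp\|_{\nu,\sigma}\le C\rho^{3/8}\|(d\nabla w)^\sharp\|_{\nu,\sigma}+C(\rho)\big(\|m_w\|_{\nu,\sigma}+\|(dg)^\sharp\|_{\nu,\sigma}+\|w\|_{L^1}\big).
$$

The left side is finite, so the first term on the right is absorbed when $\rho$ is small. ∎

## 6. Reduction to a wave equation

### 6.1. The unknowns

Let $U=G*1_{\Omega_t}$. On $\mathcal O_t$, define

$$
\Phi_j^i=\mathcal D^j\nabla^{6+i}U,\qquad F^i=\int_{\Omega_t}\nabla^{i+2}h(\xi_0)(\xi_1,\xi_1)\,dx',\qquad\Phi_j=\Phi_j^0,\qquad F=F^0 .
$$

For a smooth solution, $U$ is smooth up to $\Gamma_t$ from the outside. So the $\Phi_j$ and their gradients are bounded, and the norms used below are finite.

The flow preserves volume, and differentiation along the two flows turns $\xi_j$ into $\xi_{j+1}$. As in (1.2), $\int\nabla h(\xi_0)\cdot A\,dx'=0$. Hence

$$
\begin{aligned}
\Phi_1&=\int\nabla h\cdot\xi_1,\\
\Phi_2&=\int\nabla h\cdot\xi_2+F=u_2\cdot\Phi_0^1+F,\\
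\Phi_3&=\int\big(\nabla h\cdot\xi_3+3\nabla^2h(\xi_1,\xi_2)+\nabla^3h(\xi_1,\xi_1,\xi_1)\big)=u_2\cdot\Phi_1^1+u_3\cdot\Phi_0^1+\mathcal DF .
\end{aligned} \tag{6.1}
$$

The same formulas, with $h$ replaced by $\nabla^ih$, hold for $\Phi_j^i$. Moreover,

$$
\begin{aligned}
\mathcal DF&=\int\big(2\nabla^2h(\xi_1,\xi_2)+\nabla^3h(\xi_1,\xi_1,\xi_1)\big),\\
\mathcal D^2F&=\int\big(2\nabla^2h(\xi_1,\xi_3)+2\nabla^2h(\xi_2,\xi_2)+5\nabla^3h(\xi_1,\xi_1,\xi_2)+\nabla^4h(\xi_1,\xi_1,\xi_1,\xi_1)\big).
\end{aligned} \tag{6.2}
$$

Differentiating the identity $\nabla(f\circ X^e)=\nabla X^e\cdot(\nabla f)\circ X^e$ in time, we get

$$
\nabla\Phi_j^i=\Phi_j^{i+1}+\sum_{l=1}^j\binom jl\nabla u_l\cdot\Phi_{j-l}^{i+1}. \tag{6.3}
$$

Since $U$ is harmonic, $\Phi_j^2$ is traceless. So when $\Delta\Phi_j$ is computed from (6.3), every term contains a derivative of some $u_l$.

Differentiating the last formula in (6.1) gives the system

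$$
\mathcal D\Phi_2=\Phi_3,\qquad\mathcal D\Phi_3=u_2\cdot\nabla\Phi_2+R, \tag{6.4}
$$

where

$$
R=u_2\cdot(\Phi_2^1-\nabla\Phi_2)+2u_3\cdot\Phi_1^1+u_4\cdot\Phi_0^1+\mathcal D^2F. \tag{6.5}
$$

### 6.2. Pointwise bounds

We need one cancellation. *If $Q$ is a polynomial of degree at most $2$ and $|\beta|\ge6$, then $Q\,\partial^\beta G$ has zero integral on every plane which avoids the origin.*

To see this, take the plane to be horizontal. The horizontal Fourier transform of $G$ is $e^{-|\eta||x_3|}/(2|\eta|)$. That of $Q\,\partial^\beta G$ is therefore $O(|\eta|^{|\beta|-3})$, and it vanishes at $\eta=0$.

**Lemma 6.1.** *For $0\le j\le3$ and $0\le i\le3$,*

$$
d^{5+i}|\Phi_j^i|+d^6|\nabla\Phi_j|\lesssim d^{11/8-j/2},\qquad d^7|\Delta\Phi_j|\lesssim d^{7/4-j/2}. \tag{6.6}
$$

*Moreover,*

$$
d^{5+i}|F^i|\lesssim\min(d^{3/4},\mathcal B^2d),\qquad d^{5+i}|\Phi_1^i|\lesssim\mathcal Bd,\qquad d^5|\Phi_2|\lesssim\mathcal B^2d^{1/2}. \tag{6.7}
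$$

*Proof.* For $\Phi_0^i$, compare $\Omega_t$ with the tangent half-space at the nearest boundary point $z$. The half-space contributes zero, by the cancellation above. At distance $\rho$ from $z$, the symmetric difference of the two sets has thickness $O(\rho^{11/8})$.

For $\Phi_j^i$ with $j\ge1$, and for $F^i$, insert (3.2) and $|\nabla^ih|\lesssim D^{-7-i}$ in the integrals. For the term containing $\xi_3$, use $|J|\lesssim1+|\nabla v|$ and (2.2). The bounds on $\nabla\Phi_j$ and $\Delta\Phi_j$ follow from (6.3) and (3.2). ∎

In particular, the $\Phi_j$ and their gradients are $O(1)$ where $d\ge r_0$.

### 6.3. Estimates of the remainders

Define

$$
\begin{aligned}
\mathcal N(t)&=\|d^5\Phi_3\|_{1,s}+\|d^5\Phi_2\|_{1,s+1/2}+\|d^6\nabla\Phi_2\|_{1,s+1/2},\\
H&=d^5\big(|\Phi_3|+d|\nabla\Phi_3|+d^{-1/2}|\Phi_2|+d^{1/2}|\nabla\Phi_2|+d|\Delta\Phi_2|+|R|\big).
\end{aligned}
$$

**Proposition 6.2.** *We have $\|H\|_{1,s}\lesssim\mathcal B^N(1+\mathcal N)$.*

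*Proof.* Let $\sigma=(1+s)/2$. Then $s<\sigma<1$ and

$$
s+\kappa_1=1-\tfrac1{8q}<1,\qquad\sigma+\kappa_2=1-\tfrac1{16q}<1 .
$$

So Proposition 5.1 applies to the norms $\|\cdot\|_{1,s}$ and $\|\cdot\|_{2,\sigma}$. Introduce the majorants

$$
\mathfrak b=d+\big(\mathcal K_{5,-1}|d\nabla A|^2\big)^{1/2}+\mathcal K_{5,0}(d^4\Phi_0),\qquad
\mathfrak c=\mathfrak b+\mathcal K_{5,0}(d\nabla J)+\mathcal K_{5,0}(d^4\Phi_1).
$$

**Step 1: pointwise estimates.** Where $d\ge r_0$ we have $H\lesssim\mathcal B^N$, so we assume $d\le r_0$. We claim that, for $1\le i\le3$,

$$
d^{4+i}|\Phi_0^i|+d^i|\nabla^iu_2|\lesssim\mathfrak b,\qquad d^{4+i}|\Phi_1^i|\lesssim\mathcal B\,\mathfrak c,\qquad d|u_4|\lesssim\mathcal B^N\mathfrak b. \tag{6.8}
$$

The first bound follows from the harmonicity of $\Phi_0$, from (3.1) and from (4.3). For the second, note that $\Phi_1^i(x)$ is the $i$-th derivative at $x$ of the harmonic function $\partial_t\Phi_0+u_1(x)\cdot\nabla\Phi_0$. On the Whitney ball at $x$, this function differs from $\Phi_1$ by $O(\mathcal Bd|\nabla\Phi_0|)$. The third bound follows from (3.1) and Lemma 2.2.

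In (6.1) and (6.2), we bound each $\xi_1$ by $\mathcal BD$, and we use (4.3) for $\xi_2$ and $\xi_3$. This gives

$$
d^5|\mathcal DF|+d^{5+i}|\Phi_2^i|\lesssim\mathcal B^N\mathfrak b,\qquad d^6|\Phi_3^1|\lesssim\mathcal B^N\mathfrak c,\qquad d^5|\mathcal D^2F|\lesssim\mathcal B^N(\mathfrak c+\mathfrak b^2/d). \tag{6.9}
$$

By (6.3), $\nabla\Phi_2-\Phi_2^1=2\nabla u_1\cdot\Phi_1^1+\nabla u_2\cdot\Phi_0^1$. Using (6.8), we deduce

$$
d^5|\nabla\Phi_2-\Phi_2^1|+d^6|\Delta\Phi_2|\lesssim\mathcal B^N(\mathfrak c+\mathfrak b^2/d).
$$

By (6.5), (6.8) and (6.9), $d^5|R|$ obeys the same bound. Finally,

$$
\nabla\Phi_3=\Phi_3^1+3\nabla u_1\cdot\Phi_2^1+3\nabla u_2\cdot\Phi_1^1+\nabla u_3\cdot\Phi_0^1 ,
$$

and (3.2), (6.7), (6.8), (6.9) give $d^6|\nabla\Phi_3|\lesssim\mathcal B^N\mathfrak c$.

We have $\|\mathfrak b^2/d\|_{1,s}\approx\|\mathfrak b\|_{2,\sigma}^2$. So it suffices to prove

$$
\|\mathfrak b\|_{2,\sigma}^2+\|\mathfrak c\|_{1,s}\lesssim\mathcal B^N(1+\mathcal N).
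$$

**Step 2: estimate for $\mathfrak b$.** By (6.1), $m_A=d^5|\Phi_2-F|=d^5|u_2\cdot\nabla\Phi_0|$. By (4.2) and (6.7),

$$
\|m_A\|_{2,\sigma}^2\lesssim\|d^5\Phi_2\|_{1,s+1/2}\|d^5\Phi_2\|_{\infty,1/2}+\mathcal B^4\lesssim\mathcal B^4(1+\mathcal N).
$$

Since $|\operatorname{div}A|\lesssim\mathcal B^2$ and $\operatorname{curl}A=0$, Proposition 5.1 gives the same bound for $\|(d\nabla A)^\sharp\|_{2,\sigma}^2$. Applying (4.5) to the harmonic function $\Phi_0$, with exponent $\sigma-4$, gives the same bound for $\|d^4\Phi_0\|^2_{2,\sigma}$.

The estimate for $\mathfrak b$ now follows from Lemma 4.1. The operator $\mathcal K_{5,-1}$ is used here on $\|\cdot\|_{1,1+s}$, where it is bounded.

**Step 3: estimate for $\mathfrak c$.** By (6.1) and (4.3), $m_J\lesssim d^5|\Phi_3|+\mathcal B^N\mathfrak b$. By (2.1),

$$
\big(d|\operatorname{div}J|+d|\operatorname{curl}J|\big)^\sharp\lesssim\mathcal B(d\nabla A)^\sharp+\mathcal B^3d .
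$$

So Proposition 5.1 and Step 2 give $\|d\nabla J\|_{1,s}\lesssim\mathcal B^N(1+\mathcal N)$.

Next, (6.1), (6.3), (6.8) and (6.9) give

$$
d^5|u_2\cdot\nabla\Phi_1|\lesssim d^5|\Phi_3|+\mathcal B^N\mathfrak b,\qquad d^6|\Delta\Phi_1|\lesssim\mathcal B\,\mathfrak b .
$$

By (4.5) with exponent $s-4$, we get $\|d^4\Phi_1\|_{1,s}\lesssim\mathcal B^N(1+\mathcal N)$. Lemma 4.1 completes the proof. ∎

## 7. The energy estimate

The regularity of the vorticity beyond $C^\delta$ is needed only at the initial time.

**Lemma 7.1.** *We have $\mathcal N(0)\lesssim1$.*

*Proof.* At $t=0$ we have $\nabla U=-\mathsf S[n]$ and $\partial_tU=\mathsf S[v_0\cdot n]$. On a $C^{5/2+\alpha}$ surface, $\mathsf S$ maps $C^{3/2+\alpha}$ densities to functions which are $C^{5/2+\alpha}$ up to the boundary [19]. By the interior estimates for harmonic functions,

$$
d^{4+i}|\Phi_0^i|+d^{5+i}|\Phi_1^i|\lesssim d^{3/2+\alpha}\qquad(i=1,2).
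$$

Let $z$ be a boundary point nearest to $x$. Since $\mathcal E$ reproduces affine functions,

$$
\xi_1=\xi_0\cdot\nabla v_0(z)+O(D^{1+\alpha}).
$$

The remainder contributes $O(d^{1+\alpha})$ to $d^{5+i}F^i$. The linear part contributes $O(d^2)$: it integrates to zero on the tangent half-space by §6.2, and $\Gamma_0$ is $C^2$.

Finally, $v_0$ and $A_0$ are Lipschitz, so $d^5|\mathcal DF|\lesssim d$ and $|\nabla u_1|+|\nabla u_2|+|u_3|\lesssim1$. From (6.1) and (6.3) we conclude that

$$
d^5|\Phi_2|+d^6|\nabla\Phi_2|\lesssim d^{1+\alpha},\qquad d^5|\Phi_3|\lesssim d^{1/2+\alpha}.
$$

This suffices, because $s\le\frac12+\alpha$. ∎

**Proposition 7.2.** *We have $\sup_{[0,T]}\mathcal N\lesssim1$. Consequently $\|H(t)\|_{1,s}\lesssim\mathcal B(t)^N$.*

*Proof.* Fix a dyadic $r$ with $8\sqrt r\le r_0$, and a boundary particle $z(t)=X(t,y)$, $y\in\Gamma_0$. Let $\vartheta=\vartheta_0((x-z(t))/\sqrt r)$, where $\vartheta_0\ge0$ is smooth, equal to $1$ on $B(0,4)$, and supported in $B(0,8)$.

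With $f(\tau)=\tau^{12}(1+\tau)^{-12}$, define

$$
\rho_1=r^{-1}f'(\pi/r)\,\vartheta,\qquad\rho_2=f(\pi/r)\,\vartheta,\qquad E_r(t,y)=\int_{\mathcal O_t}\big(\rho_1|\Phi_3|^2+\rho_2|\nabla\Phi_2|^2\big)dx .
$$

Let $f_r=\min(1,d/r)^{12}$. By (3.3), and since $|u_1-\dot z|\lesssim\mathcal B|x-z|$,

$$
d\rho_1+\rho_2\lesssim f_r,\qquad d|\mathcal D\rho_1|+|\mathcal D\rho_2|\lesssim\mathcal Bf_r .
$$

Also $\nabla\rho_2=\rho_1\nabla\pi+f(\pi/r)\nabla\vartheta$, so that

$$
|\rho_1u_2-\nabla\rho_2|\lesssim f_r\big(\mathcal Bd^{-1/2}+r^{-1/2}\big).
$$

We differentiate $E_r$ using (6.4). Up to terms containing $\mathcal D\rho_1$, $\mathcal D\rho_2$, $\nabla u_1$ or $R$, the derivative equals

$$
2\int\big(\rho_1\Phi_3\,u_2\cdot\nabla\Phi_2+\rho_2\nabla\Phi_2\cdot\nabla\Phi_3\big)=2\int\Phi_3\,(\rho_1u_2-\nabla\rho_2)\cdot\nabla\Phi_2-2\int\rho_2\Phi_3\,\Delta\Phi_2 .
$$

There are no boundary terms, since the weights vanish on $\Gamma_t$. Estimating every term by means of $H$, we obtain

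$$
|\partial_tE_r|\lesssim\mathcal B\int_{B(z,8\sqrt r)}f_r\big(1+(d/r)^{1/2}\big)d^{-11}H^2\,dx .
$$

We now take the $L^{q/2}$ norm in $y$. By (4.1), the shell $\Sigma_{r'}$ contributes at most

$$
C\mathcal B\,\min(1,r'/r)^{12}\,(1+r'/r)^{1/2+2\kappa_1}\;r\,r'^{\,2s-10}\,\|H\|_{1,s}^2 .
$$

The sum over $r'$ is dominated by $r'\approx r$. Hence, by Proposition 6.2,

$$
r^{9-2s}\|\partial_tE_r\|_{L^{q/2}}\lesssim\mathcal B^N(1+\mathcal N)^2 .
$$

The same summation and Lemma 7.1 give $r^{9-2s}\|E_r(0)\|_{L^{q/2}}\lesssim1$.

Conversely, keep only the shell $\Sigma_r$ in $E_r$. Use (6.6) for the finitely many large scales, and (4.4) to recover $\Phi_2$ from its gradient. This gives

$$
\mathcal N^2\lesssim1+\sup_rr^{9-2s}\|E_r\|_{L^{q/2}} .
$$

Thus $\mathcal N(t)^2\lesssim1+\int_0^t\mathcal B^N(1+\mathcal N)^2$, and Gronwall's lemma applies. ∎

## 8. The Strichartz estimates

In this section we prove Theorem 1.6.

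### 8.1. The constant coefficient estimate

**Lemma 8.1.** *Let $a\approx1$ be a constant, $0<r\le1$ and $I=[t_0,t_1]$. Suppose that*

$$
\partial_tw=\theta+g_1,\qquad\partial_t\theta=-a|D|w+g_2\qquad\text{on }I\times\mathbf R^2 .
$$

*Then*

$$
\big\|e^{-r|D|}(\theta,r^{-1/2}w)\big\|_{L^q(I;L^\infty)}\lesssim r^{-1+\frac1{2q}}\Big(\|(\theta,r^{-1/2}w)(t_0)\|_{L^2}+\|(g_2,r^{-1/2}g_1)\|_{L^1(I;L^2)}\Big).
$$

*Proof.* The Hessian of $|\eta|^{1/2}$ is nondegenerate. By stationary phase, the kernel of $e^{\pm it\sqrt{a|D|}}$ localized at frequency $\lambda$ is $O\big(\lambda^2(1+\lambda^{1/2}|t|)^{-1}\big)$.

Since $q>2$, the $TT^*$ argument and Young's inequality show that the localized group maps $L^2$ to $L^q_tL^\infty$ with norm $O(\lambda^{1-1/(2q)})$. We conclude by Duhamel's formula and the bounds

$$
\sum_{\lambda\in2^{\mathbf Z}}\lambda^{1-\frac1{2q}+j}e^{-r\lambda/2}\lesssim r^{-1+\frac1{2q}-j},\qquad j=0,\pm\tfrac12 .
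$$

∎

### 8.2. Freezing the coefficients

Fix a small dyadic $r$. We shall estimate $\Phi_2$ and $\Phi_3$ on $\{4r\le d\le8r\}$. Split $[0,T]$ into at most $1+r^{-1/4}$ intervals $I=[t_0,t_1]$ such that

$$
\int_I\mathcal B^q\,dt\le r^{1/4}. \tag{8.1}
$$

Let $\ell=c_1r^{3/4}$, where $c_1$ is a small constant. Choose boundary particles $z_i(t)=X(t,y_i)$ such that, at all times, the balls $B(z_i,\ell)$ cover $\{d\le8r\}$ and the balls $B(z_i,2\ell)$ have bounded overlap. This is possible because $X$ is bi-Lipschitz.

Fix $I$ and $i$. We use the coordinates $\zeta=x-z_i(t)$, with fixed axes such that $e_3=n(t_0,z_i(t_0))$, and we write $a=a(t_0,z_i(t_0))$. By (8.1), $|A(t,z_i(t))-ae_3|\le r^{1/4}$ on $I$.

Therefore, in $B(z_i,4\ell)$, the surface $\Gamma_t$ is a graph whose height is at most $C(\ell r^{1/4}+\ell^{11/8})\le r/2$. In particular, the points with $|\zeta|\le2\ell$ and $\zeta_3\ge r$ are exterior and satisfy $|d-\zeta_3|\le r/2$. At these points,

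$$
|u_1-\dot z_i|\lesssim\mathcal B\ell,\qquad|u_2-ae_3|\lesssim\mathcal B\ell^{1/2}+r^{1/4}.
$$

Let $\chi=\chi_0(\zeta/\ell)$, where $\chi_0$ is smooth, equal to $1$ on $B(0,1)$, and supported in $B(0,2)$. Set $w=\chi\Phi_2$ and $\theta=\chi\Phi_3$ on $\{\zeta_3\ge r\}$. By (6.4),

$$
\partial_tw=\theta+g_1,\qquad\partial_t\theta=a\,\partial_3w+g_2,
$$

where

$$
\begin{aligned}
g_1&=-\chi(u_1-\dot z_i)\cdot\nabla\Phi_2,\\
g_2&=\chi R-\chi(u_1-\dot z_i)\cdot\nabla\Phi_3+\chi(u_2-ae_3)\cdot\nabla\Phi_2-a\Phi_2\,\partial_3\chi .
\end{aligned}
$$

Let $H_i=d^{-5}H\,1_{\{|\zeta|\le2\ell\}}$. Then

$$
r^{-1/2}|g_1|+|g_2|\lesssim\mathcal Br^{-1/4}H_i\quad(r\le\zeta_3\le2r),\qquad|\Delta w|\lesssim\ell^{-1}\zeta_3^{-1/2}H_i\quad(\zeta_3\ge r). \tag{8.2}
$$

To replace $\partial_3$ by $-|D|$, we factor $\Delta=(\partial_3-|D|)(\partial_3+|D|)$. For a smooth compactly supported function $\varphi$ on $\{\zeta_3\ge r\}$, this gives

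$$
(\partial_3+|D|)\varphi(\cdot,y)=-\int_y^\infty e^{-(y'-y)|D|}\Delta\varphi(\cdot,y')\,dy'. \tag{8.3}
$$

So on each plane $\zeta_3=y\in[r,2r]$, the pair $(w,\theta)$ solves the system of Lemma 8.1, with $g_2$ replaced by $g_2+a(\partial_3+|D|)w$.

### 8.3. Summation over the balls

Set $\beta=s-\frac92-\frac1q$. For dyadic $r'$ with $r/2\le r'\le2\ell$, let

$$
h_i(r')=\Big(\frac1{r'}\int_{\Sigma_{r'}}H_i^2\Big)^{1/2}.
$$

Group the balls $B(z_i,2\ell)$ into balls of radius $C\sqrt{r'}$, and use $\ell^2\subset\ell^q$ within each group. With Proposition 7.2, this gives

$$
\|h_i(r')\|_{\ell^q_i}\lesssim r'^\beta\|H\|_{1,s}\lesssim\mathcal B^Nr'^\beta .
$$

In the same way, the bound on $\mathcal N(t_0)$ shows that the quadratic means in $y\in[r,2r]$ of $\|(\theta,r^{-1/2}w)(t_0,\cdot,y)\|_{L^2}$ have $\ell^q_i$ norm $O(r^\beta)$.

By (8.2) and (8.3), the corresponding means of the source terms have $\ell^q_i$ norm at most

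$$
C\mathcal B^N\Big(r^{-1/4}r^\beta+\ell^{-1}\sum_{r'\ge r/2}r'^{1/2+\beta}\Big)\lesssim\mathcal B^Nr^{-1/4}r^\beta .
$$

By (8.1), the integral of this quantity over $I$ is $O(r^\beta)$.

Let $Y_i(t)$ be the mean over $y\in[r,2r]$ of $\|e^{-r|D|}(\theta,r^{-1/2}w)(t,\cdot,y)\|_{L^\infty}$. Lemma 8.1 and Minkowski's inequality give

$$
\Big\|\sup_iY_i\Big\|_{L^q(I)}\le\big\|\,\|Y_i\|_{L^q(I)}\big\|_{\ell^q_i}\lesssim r^{\beta-1+\frac1{2q}}. \tag{8.4}
$$

### 8.4. End of the proof of Theorem 1.6

It remains to pass from $Y_i$ to pointwise values. Let $\varphi=\chi\Phi_j$, with $j=2$ or $3$. By (6.6), on $\{\zeta_3\ge r\}$,

$$
|\Delta\varphi|\lesssim\zeta_3^{-7+11/8-j/2}\big(\zeta_3^{3/8}+\zeta_3/\ell\big).
$$

The Poisson semigroup is a contraction on $L^\infty$. So (8.3) bounds $(\partial_3+|D|)\varphi$ by $Cr^{-6+13/8-j/2}$. Hence, for $y\in[r,2r]$ and $y'\in[3r,9r]$,

$$
\big\|\varphi(\cdot,y')-e^{-(y'-y)|D|}\varphi(\cdot,y)\big\|_{L^\infty}\lesssim r^{-5+13/8-j/2}.
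$$

Every exterior point with $4r\le d\le8r$ lies in some $B(z_i,\ell)$, at a height $y'\in[3r,9r]$. Since $y'-y\ge r$, at such a point we have

$$
d^5|\Phi_3|+d^{9/2}|\Phi_2|\lesssim r^5\sup_iY_i+r^{1/8}.
$$

We raise (8.4) to the power $q$ and sum over the $O(r^{-1/4})$ intervals. The resulting exponent of $r$ is

$$
5+\beta-1+\frac1{2q}-\frac1{4q}=s-\frac12-\frac3{4q}=\frac1{8q}.
$$

This proves the estimate at dyadic scales, and hence Theorem 1.6. ∎

## 9. A priori estimates and existence

### 9.1. Recovering the control norm

Set $\mathcal S(t)=\|d^5\Phi_2\|_{\infty,1/2+\delta}+\|d^5\Phi_3\|_{\infty,\delta}$.

**Lemma 9.1.** *Under Assumption 1.4 and (1.4), we have $\mathcal B\lesssim1+\mathcal S$.*

*Proof.* Only the bounds which do not involve $\mathcal B$ are used here. By (6.1), (3.2) and (6.7),

$$
m_A\lesssim d^5|\Phi_2|+d^{3/4},\qquad m_J\lesssim d^5|\Phi_3|+d^{1/4}.
$$

By (2.1) and (2.2),

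$$
(d\operatorname{div}A)^\sharp\lesssim d^{3/4},\qquad\big(d|\operatorname{div}J|+d|\operatorname{curl}J|\big)^\sharp\lesssim d^{1/4}.
$$

Also $\|J\|_{L^1}\lesssim1+\|\nabla v\|_{L^1}\lesssim1$. Proposition 5.1 with $\nu=\infty$ therefore gives

$$
\|(d\nabla A)^\sharp\|_{\infty,1/2+\delta}+\|(d\nabla J)^\sharp\|_{\infty,\delta}\lesssim1+\mathcal S .
$$

Morrey's inequality on Whitney balls, summed along chains of such balls, shows that

$$
\|w\|_{C^\gamma}\lesssim\|(d\nabla w)^\sharp\|_{\infty,\gamma}+\|w\|_{L^1},\qquad0<\gamma\le\tfrac34 .
$$

This bounds $A$ in $C^{1/2+\delta}$ and $J$ in $C^\delta$. The last estimate of Lemma 2.2 then bounds $v$ in $C^{1+\delta}$. ∎

### 9.2. Proof of Theorem 1.5

Suppose that (1.4) holds on $[0,T]$. For a small dyadic $\rho$, we estimate $\mathcal S$ by Theorem 1.6 on the shells $\Sigma_r$ with $r<\rho$, and by (6.6) where $d\ge\rho$. Since $\frac1{8q}=2\delta$, Lemma 9.1 gives

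$$
\|\mathcal B\|_{L^q(0,T)}\le C\Big(\sum_{r<\rho}r^\delta+T^{1/q}\rho^{-1/4}\Big).
$$

We choose first $\rho$, and then $T_1$, so that the right side is at most $\frac12\varepsilon^{1/q}$ for $T\le T_1$. For a smooth solution, $\int_0^t\mathcal B^q$ is continuous in $t$ and vanishes at $t=0$. The theorem follows by continuity. ∎

### 9.3. Proof of Theorem 1.2

**Step 1: approximation of the data.** Write $\Omega_0=\chi(\Omega_*)$, with $\Omega_*$ smooth and $\chi$ a $C^{5/2+\alpha}$ diffeomorphism. The Piola transform

$$
\tilde v=(\det\nabla\chi)(\nabla\chi)^{-1}\,v_0\circ\chi
$$

is divergence free and of class $C^{1+\alpha}$. Its normal trace is of class $C^{3/2+\alpha}$ and has mean zero.

Solving a Neumann problem, write $\tilde v=\nabla\phi+\tilde v'$, where $\phi\in C^{5/2+\alpha}$ is harmonic and $\tilde v'$ is tangent to $\partial\Omega_*$. We approximate $\phi$ by smoothing its Neumann data, preserving the mean. We approximate $\tilde v'$ by mollifying an extension and applying the Leray projector, which is bounded on $C^{1+\alpha}(\overline\Omega_*)$. Finally, we push the sum forward by the Piola transform associated with a mollification $\chi_k$ of $\chi$.

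This produces smooth data with uniform bounds in items 1 and 2 of Assumption 1.4. The maps $\chi_k$ converge in $C^2$, and the pulled back velocities converge in $C^1$. By the Schauder estimates, the Taylor coefficients converge uniformly. So item 3 holds for large $k$, with $c_0=\frac12\min a_0$.

**Step 2: a uniform time of existence.** By Theorem 1.5 and Lemma 2.1, the corresponding smooth solutions satisfy the continuation conditions of Theorem 1.1 (i) up to a time $T$ independent of $k$. So they exist on $[0,T]$. They obey (1.4) and the bounds of Lemmas 2.1 and 2.2, uniformly in $k$.

**Step 3: passage to the limit.** On the fixed domain $\Omega_*$, let $Y_k=X_k\circ\chi_k$ and $P_k=p_k\circ Y_k$. Then:

- $Y_k$ and $P_k$ are bounded in $L^\infty_tC^{1+\delta}$;
- $\partial_tY_k$ and $\partial_tP_k$ are bounded in $L^q_tC^{1+\delta}$;
- $\partial_tY_k$ and $\partial_t^2Y_k$ are bounded in $L^\infty_tC^{3/8}$;
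- $\partial_t^3Y_k$ is bounded in $L^q_tC^\delta$.

By Ascoli's theorem, along a subsequence, $Y_k$ and $P_k$ converge in $C_tC^1$, while $\partial_tY_k$ and $\partial_t^2Y_k$ converge uniformly. The limit $(Y,P)$ satisfies

$$
(\nabla Y)^T\partial_t^2Y+\nabla P=0,\qquad\det\nabla Y=\det\nabla\chi,\qquad P|_{\partial\Omega_*}=0 .
$$

The maps $Y(t,\cdot)$ are uniformly bi-Lipschitz. Hence $\Omega_t=Y(t,\Omega_*)$, $v=\partial_tY\circ Y^{-1}$ and $p=P\circ Y^{-1}$ solve (1.1) with the given data. The lower bound on $a$ is preserved. The other bounds in Theorem 1.2 follow by lower semicontinuity and Fatou's lemma.

**Step 4: uniqueness.** The surfaces $\Gamma_t$ are bounded in $C^{11/8}$ and uniformly close to $\Gamma_0$. After decreasing $T$, they stay in a fixed $C^{5/4}$ collar. The solution therefore belongs to the class of Theorem 1.1 (ii), in which it is unique. ∎
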